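\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\Gap}{\mathrm{Gap}}
\newcommand{\TV}{\mathrm{TV}}

\title{Approximating Distances by Distributed Sketching\\ Takes $\Theta(\log\log n)$ Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the distributed sketching model, also known as the broadcast congested clique, every vertex of an $n$-vertex graph sees its own neighborhood and broadcasts one short message per round. With messages of polylogarithmic length, one round suffices for connectivity, spectral sparsification and expander decomposition. For approximating distances within a polylogarithmic factor, the best known protocol takes $O(\log n/\log\log n)$ rounds, and even a single round had not been ruled out.

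We show that $\Theta(\log\log n)$ rounds are necessary and sufficient. The lower bound holds for arbitrary randomized protocols and for one pair of vertices fixed in advance. It also shows that any constant number of rounds forces polynomial stretch or polynomial message length, and that a complete sequence of expander decompositions takes $\Omega(\log\log n)$ rounds. Our main tool is a \emph{masking graph}: a random graph with terminals that are far apart, such that the first round of any protocol is almost independent of the edges added between the terminals. The matching protocol outputs an $O(\log^2 n)$-spanner.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\newpage

\section{Introduction}

Expander decompositions are often used in sequences. One decomposes the graph, deals with the edges inside the clusters, and repeats on the edges between them. After $O(\log n)$ levels every edge lies inside an expander. Expanders have small diameter, so such a sequence determines all distances up to a polylogarithmic factor.

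Filtser, Kapralov and Makarov~\cite{FKM23} showed that one level can be computed from a small sketch of the graph. Chen, Kapralov, Makarov and Mazzali~\cite{CKMM24} removed the dependence of the sketch size on the conductance, and asked how the cost grows with the number of levels. Distances are the basic application at stake. An early version of~\cite{FKM23} contained a streaming distance oracle, which its authors withdrew.

Like the connectivity sketch of Ahn, Guha and McGregor~\cite{AGM12a}, the sketch of~\cite{FKM23} compresses each neighborhood separately. It is therefore a one-round protocol in the \emph{distributed sketching} model~\cite{BMN11}, where in each round every vertex broadcasts a short message that depends on its neighborhood and on the earlier messages. Filtser, Kapralov and Nouri~\cite{FKN21} began the study of distances in this model. With polylogarithmic messages they obtained a spanner of stretch $\wt O(n^{2/3})$ in one round, and of stretch $O(n^{2/r}\log n)$ in $r$ rounds. Polylogarithmic stretch thus takes $O(\log n/\log\log n)$ rounds. They suggested that their one-round bound is optimal, and asked for the right tradeoff between stretch, size and adaptivity. To our knowledge, no lower bound has excluded polylogarithmic stretch in a single round of arbitrary messages. This paper answers the following question.

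\begin{center}
\fbox{How many rounds of sketching does it take to approximate distances?}
\end{center}

Our \textbf{first contribution}, and the main one, is a lower bound for every number of rounds. Let $\Gap(n,k,t)$, for $k\le t$, be the problem of deciding whether vertices $1$ and $2$ of a graph on $[n]$ are at distance at most $k$ or more than $t$.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large, $r\ge1$ and $t\ge 4r+1$. If an $r$-round protocol with public coins and $b$-bit messages solves $\Gap(n,4r+1,t)$ with probability at least $2/3$, then
\[
\max\{b,\;t,\;\lceil\log n\rceil\}\;>\;n^{1/(3\cdot 20^{r})}.
\]
For $r=1$, moreover, $t^9b^4=\Omega(n)$.
\end{theorem}

Our \textbf{second contribution} is a protocol with the same doubly exponential rate of progress.

\begin{theorem}\label{thm:upper}
There is a constant $c$ such that for $c\log^5n\le b\le n$, a protocol with $b$-bit messages outputs an $O(\log^2n)$-spanner with high probability in $O\big(1+\log\frac{\log n}{\log b}\big)$ rounds.
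\end{theorem}

Together they settle the round complexity.

\begin{corollary}\label{cor:tight}
Let $c$ be a large enough constant, $c\log^5 n\le b\le n$ and $c\log^2n\le\alpha\le b^{O(1)}$. With $b$-bit messages, approximating distances within a factor $\alpha$ takes $\Theta\big(1+\log\frac{\log n}{\log b}\big)$ rounds, whether for one fixed pair or for all pairs. For polylogarithmic $b$ and $\alpha$ this is $\Theta(\log\log n)$.
\end{corollary}

It also follows that the one-round algorithm for a single expander decomposition cannot be extended to all levels.

\begin{corollary}\label{cor:red}
With polylogarithmic messages, computing a complete sequence of expander decompositions of conductance $\phi\ge1/\polylog(n)$ takes $\Omega(\log\log n)$ rounds.
\end{corollary}

Theorem~\ref{thm:lower} separates distributed sketching from dynamic streams. Two passes over a dynamic stream give stretch $2^k$ in space $\wt O(n^{1+1/k})$~\cite{KW14}. For $k=\sqrt{\log n}$, both the stretch and the space per vertex are $2^{O(\sqrt{\log n})}$. The same parameters need $\Omega(\log\log n)$ rounds of distributed sketching.

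Two quantitative gaps remain when the messages are polylogarithmic and the stretch is polynomial. For one round we prove stretch $\wt\Omega(n^{1/9})$, short of the $n^{2/3}$ suggested in~\cite{FKN21}. For stretch $n^{\delta}$ we prove that $\Omega(\log\frac1\delta)$ rounds are needed, while~\cite{FKN21} use $O(\frac1\delta)$.

\subsection{Masking graphs}

A single round finds the connected components of any graph, so it cannot miss an edge that joins two components. We show that it can miss edges whose endpoints are connected but far apart, and indeed an entire graph of such edges.

\begin{theorem}\label{thm:mask}
There is a constant $c_0$ with the following property. Let $h\ge2$, $t,b\ge1$, $\eps\in(0,1)$ and $n\ge c_0\,h^{20}t^9b^4\eps^{-8}$. There is a random graph $B$ on $[n]$, with random terminals $u_1,\dots,u_h$ at pairwise distance at least $t$, such that for every one-round protocol with $b$-bit messages and every graph $H$ on $[h]$, the transcripts on $B$ and on $B\cup\{u_iu_j: ij\in H\}$ are within total variation distance $\eps$. This holds even when the transcripts are accompanied by the names of the terminals.
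\end{theorem}

The messages may be arbitrary functions of the neighborhoods, and $H$ may be any graph. We can therefore take $H$ to be a hard instance for one round fewer.

\subsection{Related work}

The hard instance proposed in~\cite{FKN21} is a long chain of dense random blocks with one additional long edge. Chen, Khanna and Li~\cite{CKL22} proved that the $n^{2/3}$ bound is essentially optimal for one round of \emph{linear} measurements of the neighborhoods, on graphs whose edge weights lie within a constant ratio. Their proof analyzes effective resistances in matrix-weighted graphs. Our masking graph also has long chains of blocks, but its analysis uses no linearity. For dynamic streams, stretch $k^{O(1)}$ in $O(\log k)$ passes and space $\wt O(n^{1+1/k})$ is due to~\cite{AGM12b}. As noted in~\cite{FKN21}, the algorithms of~\cite{AGM12b,KW14} pool space among many vertices and do not give short messages.

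For connectivity in one round, $\Theta(\log^3n)$ bits are optimal with public coins~\cite{AGM12a,NY19,Yu21}, and deterministic protocols need $\Omega(n^{1/3})$ bits~\cite{RT26}. From Nelson and Yu~\cite{NY19} we take the idea that a small set of vertices can say little about a typical one of its many neighbors. Round elimination for graph problems with many players goes back to~\cite{ANRW15}. In the present model, Assadi, Kol and Zhang~\cite{AKZ22} used it to prove $\Omega(\log\log n)$ bounds for maximal independent set and maximal matching. We also use the standard simulation of a low-information message by rejection sampling (see~\cite{HJMR10}).

Our protocol repeatedly discards edges that already have short detours, as in~\cite{FKN21}, and forms clusters around random centers, as in~\cite{BS07}. It uses a spanner version of the sampling lemma of~\cite{KKT95}, peeling on a sampled graph (compare~\cite{ELM18}), and the reconstruction of degenerate graphs from~\cite{BMN11}. As in~\cite{FKM23}, independent samples taken in parallel serve the successive steps of a sequential process.

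\subsection{Preliminaries}

Input graphs are simple, undirected and unweighted. Logarithms are in base $2$, and $\wt O,\wt\Omega$ hide polylogarithmic factors in $n$. ``With high probability'' (w.h.p.) means with probability $1-n^{-C}$ for any desired constant $C$. A subgraph $K$ of $G$ is an \emph{$\alpha$-spanner} if $d_K\le\alpha\cdot d_G$. An \emph{$\alpha$-approximation} of a distance $d$ is a number in $[d,\alpha d]$.

\paragraph{Distributed sketching.} The vertices have names in $[n]$. In each round, every vertex broadcasts a message that may depend on its name, the set of names of its neighbors, all earlier messages and the public coins. The message length is a bound for each vertex in each round. The output is a function of the messages and the coins. Computation is unrestricted, and the error bound must hold for every input.

\paragraph{Expander decompositions.} We use the definition of~\cite{FKM23}. A partition of the vertices has conductance $\phi$ if every cluster induces a $\phi$-expander once self-loops are added to preserve degrees. Isolated vertices are singleton clusters. A \emph{complete sequence} consists of such partitions $\mathcal C_1,\mathcal C_2,\dots$, where $\mathcal C_i$ decomposes the graph of the edges that are cut by all earlier partitions, and no edge is cut by all of them.

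\paragraph{Information.} We write $I$ for mutual information in bits and $\TV$ for total variation distance. Besides the chain rule and data processing, we use three standard facts. The last two are forms of Pinsker's inequality.
\begin{enumerate}
\item[(F1)] If $X_1,\dots,X_m$ are independent given $Z$, and $Q$ has $k$ bits, then $\sum_iI(X_i;Q\mid Z)\le k$.
\item[(F2)] If $I(X;Y\mid Z)\le\eta$, then replacing $X$ by a fresh sample from its law given $Z$ changes the law of $(X,Y,Z)$ by at most $\sqrt\eta$ in total variation.
\item[(F3)] If $z$ is a uniform bit and $I(z;Y)\le\eta$, then the laws of $Y$ given $z=0$ and given $z=1$ are within total variation distance $\sqrt{2\eta}$.
\end{enumerate}

\section{Technical overview}

\subsection{Hiding a long edge}

Lower bounds that split the edges among a few players cannot prove Theorem~\ref{thm:lower}, since each player could send a spanner of its own edges. We have to argue about the individual vertices. We also have to allow for cancellation: in a linear sketch, the sum of the messages of a vertex set reveals information about the edges leaving the set.

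\paragraph{A short edge.} Take two small sets of vertices, called \emph{hubs}, and attach a large number of constant-depth \emph{gadgets} to each. Pair up the gadgets of the two hubs, and join the centers of each pair by an edge with probability $1/2$. The hubs send far fewer bits than there are pairs, so they say almost nothing about a typical pair. A gadget says little about its own joining edge, because its vertices cannot tell which of their neighbors matter. A typical joining edge is therefore invisible.

\paragraph{Moving the edge along a path.} Now arrange hubs along a path, with such pairs between consecutive hubs, and let $u$ and $v$ be centers at the two ends. Imagine a copy of $v$ at the second hub, a copy of $u$ at the third, and so on alternately. Each copy may or may not see the other name among its neighbors. Switching two consecutive copies together amounts to adding or deleting a short edge, which is invisible. If the path has odd length, we can switch on the first, third, fifth, \dots\ pairs and then switch off the second, fourth, \dots\ pairs. Only the two ends remain switched. This is exactly the long edge $uv$.

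\paragraph{Removing the copies.} The copies do not exist in a real graph, and changing a name can change a nonlinear message completely. We deal with this in two steps. First, each center is separated from its hub by a \emph{shield} of private vertices, so the hub never sees the name of the center. Second, we show that the edges of a typical gadget are almost independent of everything else once the gadget's own messages are known. We may then resample those edges from the gadget's messages, and recompute the messages under a different name. This operation preserves indistinguishability, and it removes the copies.

\subsection{Eliminating a round}

Given a protocol for large graphs, the players of a small graph $H$ act as the terminals of a masking graph. They skip the first round by sampling its transcript with public coins. Each of them then samples the edges of its own gadget consistently with that transcript. The independence property above allows them to do this separately. A gadget has many more edges than $H$, but they carry only about $b$ bits of information on $H$, so a player can announce them with about $b$ bits. After that, the rest of the masking graph is sampled publicly. The graph shrinks polynomially with each eliminated round, which gives $\Omega(\log\log n)$.

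\subsection{The protocol}

We keep the edges that have no short detour yet oriented with out-degree at most $\Delta$, and reduce $\Delta$ to $\Delta^{7/8}$ in five rounds. The difficulty is that a vertex can announce only a few edges and does not know which ones are useful. We let every vertex announce random \emph{pairs} of its neighbors. From these, everyone computes an order of the vertices in which each vertex is paired with only a few distant later vertices. If every vertex then attaches to its last neighbor in this order, only few edges into any given vertex are left without a detour.

\subsection{Roadmap}

Section~\ref{sec:mask} constructs masking graphs and proves Theorem~\ref{thm:mask}. Section~\ref{sec:elim} eliminates a round and proves Theorem~\ref{thm:lower} and Corollary~\ref{cor:red}. Section~\ref{sec:upper} gives the protocol and proves Theorem~\ref{thm:upper} and Corollary~\ref{cor:tight}.

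\section{Masking Graphs}\label{sec:mask}

\subsection{Construction}

Fix $h,t,b,\eps$ as in Theorem~\ref{thm:mask}. Let $L$ be the least odd integer that is at least $\max\{t,3\}$, and set
\[
\lambda=\lceil 4h^2L/\eps\rceil^2,\qquad \gamma=\lambda^{-1/2},\qquad
\sigma=\lambda b,\qquad \rho=\lambda b\sigma,\qquad J=\lambda b\rho .
\]
We first describe a random graph on abstract vertices, and give them names afterwards.

The \emph{skeleton} is obtained from the complete graph on $[h]$ by replacing every edge with a path of $L$ edges. Each skeleton node $a$ has a \emph{hub} of $\rho$ vertices. A \emph{gadget} $g$ at $a$ consists of a \emph{center} and a \emph{shield} of $\sigma$ vertices. Every center--shield pair and every shield--hub pair is an edge with probability $1/2$. We call these random edges the \emph{wiring} $O_g$. A \emph{leaf} of a gadget is a further vertex adjacent only to its center. There are three kinds of gadgets.
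\begin{itemize}
\item \textbf{Slots.} Each node has one slot, without leaves. The center of the slot at node $i\in[h]$ is the \emph{terminal} $u_i$.
\item \textbf{Spares.} For every $c\in\{0,\dots,h\}$, each node has $J$ spare gadgets with $c$ leaves each.
\item \textbf{Links.} For every skeleton edge $aa'$ and all $c,c'\in\{0,\dots,h\}$, there are $J$ links. A link consists of a gadget at $a$ with $c$ leaves, a gadget at $a'$ with $c'$ leaves, and a uniform bit. The two centers are adjacent if the bit is $1$.
\end{itemize}
All random choices are independent. For $i=1,2$ we add a path $s_i,p_i,u_i$ with new vertices $s_i,p_i$.

The skeleton has at most $h^2L$ nodes and edges, so there are $O(h^4LJ)$ gadgets. Each has $O(\sigma)$ vertices, including its leaves. The total number of vertices is therefore
\[
O(h^4LJ\sigma)=O(h^4L\lambda^4b^4)=O(h^{20}t^9b^4\eps^{-8}),
\]
and we choose $c_0$ so that this is at most $n$. Add isolated vertices to reach exactly $n$. Finally, let the \emph{naming} $\pi$ give $s_1,s_2$ the names $1,2$, and give all other vertices their names by a uniformly random bijection. The result is $B$. For a graph $H$ on $[h]$, let $G_H=B\cup\{u_iu_j:ij\in H\}$.

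\begin{lemma}\label{lem:dist}
The terminals are at pairwise distance at least $L$ in $B$. Moreover,
\[
\min\{d_H(1,2),L\}+4\;\le\; d_{G_H}(s_1,s_2)\;\le\; d_H(1,2)+4 .
\]
\end{lemma}
\begin{proof}
Map the hub and the gadgets at $a$, with their leaves, to $a$. Every edge among these vertices of $B$ maps to a node or an edge of the skeleton, which gives the first claim. A simple path from $u_1$ to $u_2$ in $G_H$ either uses only edges of $H$, or contains a path of $B$ between two distinct terminals. This gives the second.
\end{proof}

\subsection{Modes and resampling}

Fix a one-round protocol with $b$-bit messages, and fix its coins. A message is now a function of the sender's name and the set of names of its neighbors.

A \emph{mode} of a slot $g$ is a pair $(x,D)$, where $x$ is the center of $g$ or a terminal, and $D\subseteq\{u_1,\dots,u_h,p_1,p_2\}\setminus\{x\}$ has size at most $h$. The \emph{report} of $g$ in this mode is the list of messages that its center and shield would send if the center had the name $\pi(x)$, and if its neighbors outside the shield had the names $\pi(D)$. The report is a function of $\pi$ and $O_g$. The report of a spare or a link is the list of actual messages of its centers and shields.

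Let $Y$ be the list of messages of all vertices other than the centers and shields of the slots. It does not depend on $H$. For an assignment $\mu$ of modes to the slots, let $\Pi^\mu$ consist of $\pi$, $Y$ and the reports of the slots in these modes. Several slots may use the same $x$, so $\Pi^\mu$ need not come from a graph. In $G_H$ each slot has a \emph{true mode}, given by its center and that center's neighbors outside the shield. We write $\Pi^H$ for $\Pi^\mu$ with the true modes. This is the transcript on $G_H$ together with $\pi$.

\begin{lemma}\label{lem:crowd}
Let $\pi,Z,U_0,\dots,U_J$ be independent, let $M_j$ be a function of $(\pi,U_j)$, and let $Q$ be a $k$-bit function of all these variables. If $I(U_j;Q\mid\pi,Z,M_0,\dots,M_J)$ is the same for all $j$, then
\[
I(U_0;\,Q,Z,M_1,\dots,M_J\mid\pi,M_0)\le k/J .
\]
\end{lemma}
\begin{proof}
Given $\pi$, the tuple $(Z,M_1,\dots,M_J)$ is independent of $(U_0,M_0)$. The left side therefore equals $I(U_0;Q\mid\pi,Z,M_0,\dots,M_J)$. Under this conditioning $U_0,\dots,U_J$ are still independent, so by (F1) the $J+1$ equal terms sum to at most $k$.
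\end{proof}

\begin{lemma}[Resampling]\label{lem:resample}
Let $M_g$ be the report of a slot $g$ in any mode, and let $O_{-g}$ be the wirings of the other slots. Replacing $O_g$ by a fresh sample from its law given $(\pi,M_g)$ changes the law of $(\pi,Y,O_{-g},M_g,O_g)$ by at most $\gamma$ in total variation.
\end{lemma}
\begin{proof}
Let $g$ be at node $a$, in mode $(x,D)$. Let $(U_0,M_0)=(O_g,M_g)$, and let $(U_j,M_j)$ for $1\le j\le J$ be the wirings and reports of the spares at $a$ with $|D|$ leaves. Let $Z$ consist of all other wirings and all link bits. Let $Q$ be the $\rho b$ bits sent by the hub of $a$.

We check the symmetry required by Lemma~\ref{lem:crowd}. Exchange the names of $x$, of the shield of $g$ and of $D$ with the names of the center, the shield and the leaves of the $j$th spare. At the same time exchange $U_0$ and $U_j$. This preserves the distribution, transforms $\pi$ bijectively and exchanges $M_0$ with $M_j$. It fixes $Z$ and the other $M_i$. It also fixes $Q$, since hub vertices are adjacent only to shields, and each of them sees the same set of names as before.

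The pair $(Y,O_{-g})$ is a function of $(\pi,Q,Z,M_1,\dots,M_J)$. Hence Lemma~\ref{lem:crowd} gives $I(O_g;Y,O_{-g}\mid\pi,M_g)\le\rho b/J=\gamma^2$. Now apply (F2).
\end{proof}

\begin{lemma}[Cancellation]\label{lem:cancel}
Suppose that $\mu$ and $\mu'$ give the same mode to a slot $g$. Obtain $\nu$ and $\nu'$ from them by changing the mode of $g$ to the same new mode. Then
$\TV(\Pi^\nu,\Pi^{\nu'})\le\TV(\Pi^\mu,\Pi^{\mu'})+2\gamma$.
\end{lemma}
\begin{proof}
Consider the random map that samples a wiring of $g$ from its law given $(\pi,M_g)$ in the old mode, and replaces $M_g$ by the report of that wiring in the new mode. The reports of the other slots are functions of $(\pi,O_{-g})$. So by Lemma~\ref{lem:resample} the map takes $\Pi^\mu$ to within $\gamma$ of $\Pi^\nu$, and $\Pi^{\mu'}$ to within $\gamma$ of $\Pi^{\nu'}$. Applying the same map to two distributions does not increase their distance.
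\end{proof}

\subsection{Hiding the edges}

\begin{lemma}[Short edge]\label{lem:short}
Let $g,g'$ be the slots at adjacent nodes $a,a'$. Suppose that $\mu$ gives them modes $(x,D)$ and $(x',D')$, where $\{x\},\{x'\},D,D'$ are pairwise disjoint and $|D|,|D'|<h$. Let $\mu'$ agree with $\mu$, except that it gives them the modes $(x,D\cup\{x'\})$ and $(x',D'\cup\{x\})$. Then $\TV(\Pi^\mu,\Pi^{\mu'})\le4\gamma$.
\end{lemma}
\begin{proof}
Let $z$ be a uniform bit. Let $M_g,M_{g'}$ be the two reports under $\mu$ if $z=0$, and under $\mu'$ if $z=1$. Let $O^*$ be the wirings of all other slots. We show that
\begin{equation}\label{eq:short}
I(z;\,\pi,Y,O^*,M_g,M_{g'})\le6/\lambda .
\end{equation}
The other reports are functions of $(\pi,O^*)$, so (F3) then gives the bound $\sqrt{12/\lambda}\le4\gamma$.

\emph{The rest of the graph.} Set $U_0=(O_g,O_{g'},z)$ and $M_0=(M_g,M_{g'})$. For $1\le j\le J$, let $U_j$ consist of the two wirings and the bit of the $j$th link on $aa'$ with leaf counts $(|D|,|D'|)$, and let $M_j$ be its report. Let $Z$ consist of all other wirings and link bits, and let $Q$ be the $2\rho b$ bits sent by the hubs of $a$ and $a'$. The two slots behave as a link with centers $x,x'$, leaf sets $D,D'$ and bit $z$. Exchanging names as in Lemma~\ref{lem:resample}, we see that Lemma~\ref{lem:crowd} applies. Thus
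\begin{equation}\label{eq:rest}
I(z;\,Y,O^*\mid\pi,M_g,M_{g'})\le2\rho b/J=2/\lambda .
\end{equation}

\emph{One gadget.} Write $M_g=(m,(m_w)_w)$, where $m$ is the message of the center and $w$ ranges over the shield. Let $\xi_w$ indicate the edge from the center to $w$. The message $m$ is determined by $\pi$ and the $\sigma+1$ independent uniform bits $z,(\xi_w)_w$. These bits indicate whether $x'$ and the shield vertices are neighbors of $x$. The names of those $\sigma+1$ vertices are exchangeable, so all the bits have the same mutual information with $m$ given $\pi$. By (F1),
\[
I(z;m\mid\pi)\le b/\sigma=1/\lambda .
\]
In the same way, a shield vertex $w$ has $\rho+1$ potential neighbors with exchangeable names, namely $x$ and the hub. So $I(\xi_w;m_w\mid\pi)\le b/\rho$. Given $\pi$, the pairs $(\xi_w,m_w)$ are independent, and $(m_w)_w$ depends on $(z,m)$ only through $(\xi_w)_w$. Therefore
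\[
I\big(z;(m_w)_w\mid\pi,m\big)\le I\big((\xi_w)_w;(m_w)_w\mid\pi\big)\le\sigma b/\rho=1/\lambda .
\]
Hence $I(z;M_g\mid\pi)\le2/\lambda$, and likewise for $g'$.

The two reports are independent given $(z,\pi)$, so $I(z;M_g,M_{g'}\mid\pi)\le4/\lambda$. Since $z$ is independent of $\pi$, adding \eqref{eq:rest} proves \eqref{eq:short}.
\end{proof}

\begin{lemma}\label{lem:hide}
For every graph $H$ on $[h]$ we have $\TV(\Pi^H,\Pi^\emptyset)\le3h^2L\gamma$.
\end{lemma}
\begin{proof}
It suffices to prove $\TV(\Pi^{H},\Pi^{H+ij})\le6L\gamma$ for $ij\notin H$, since $H$ has at most $h^2/2$ edges. Let $g_0,\dots,g_L$ be the slots along the skeleton path from $i$ to $j$. Set $x_k=u_i$ for even $k$ and $x_k=u_j$ for odd $k$. As $L$ is odd, $x_0$ and $x_L$ are the true centers of $g_0$ and $g_L$.

Let $\mu$ give $g_k$ the mode $(x_k,\emptyset)$ for $0<k<L$, and give every other slot its true mode in $G_H$. To \emph{switch on} $g_k$ means to add the vertex of $\{u_i,u_j\}\setminus\{x_k\}$ to the set in its mode, and to \emph{switch off} means to remove it. Starting from $\mu$, switch on the pairs
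\[
(g_0,g_1),\ (g_2,g_3),\ \dots,\ (g_{L-1},g_L),
\]
one pair at a time. Then switch off the pairs
\[
(g_1,g_2),\ (g_3,g_4),\ \dots,\ (g_{L-2},g_{L-1}).
\]
Each of these $L$ steps is an instance of Lemma~\ref{lem:short}. Indeed, since $L\ge3$, every pair contains an interior slot, whose set is empty when it is off. The set of an end slot that is off has fewer than $h$ elements and contains neither $u_i$ nor $u_j$. So the final assignment $\mu'$ satisfies $\TV(\Pi^\mu,\Pi^{\mu'})\le4L\gamma$.

In $\mu'$ the slots $g_0$ and $g_L$ have their true modes in $G_{H+ij}$, and all other slots have the same modes as in $\mu$. Apply Lemma~\ref{lem:cancel} to each of $g_1,\dots,g_{L-1}$, restoring its true mode in both assignments. This turns $\Pi^\mu$ into $\Pi^H$ and $\Pi^{\mu'}$ into $\Pi^{H+ij}$, at an additional cost of $2(L-1)\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mask}]
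The distances are given by Lemma~\ref{lem:dist}. For each value of the coins, Lemma~\ref{lem:hide} bounds the distance between the transcripts, accompanied by $\pi$, by $3h^2L\gamma\le3\eps/4$.
\end{proof}

\section{Round Elimination via Masking Graphs}\label{sec:elim}

\begin{lemma}\label{lem:elim}
Let $h,t,b,\eps,n$ be as in Theorem~\ref{thm:mask}, and let $k+4\le t$. Suppose that $\Gap(n,k+4,t)$ has a protocol $\mathcal P$ with $r\ge1$ rounds and error at most $\delta$, with $b$-bit messages in the first round and $b'$-bit messages afterwards. Then $\Gap(h,k,t)$ has a protocol with $r-1$ rounds and error at most $\delta+2\eps$. Its messages have $b+b'+\lceil\log(h/\eps)\rceil$ bits in the first round and $b'$ bits afterwards.
\end{lemma}
\begin{proof}
On input $H$, the $h$ players simulate $\mathcal P$ on $G_H$, with player $i$ acting as $u_i$. By Lemma~\ref{lem:dist}, the correct answers for $H$ and $G_H$ agree. The coins of $\mathcal P$ are public, and we fix them in the analysis.

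If $r=1$, sample $\Pi^\emptyset$ publicly and return the output of $\mathcal P$ on it. By Lemma~\ref{lem:hide} the error grows by at most $\eps$. Assume now that $r\ge2$. Write $O_i$ for the wiring of the slot of $u_i$, and set $R=2^{b+\lceil\log(h/\eps)\rceil}$. The simulation is as follows.
\begin{enumerate}
\item Publicly sample $\Pi$ from the law of $\Pi^\emptyset$. It fixes $\pi$ and serves as the first round of $\mathcal P$.
\item For each $i$, publicly sample $R$ independent candidates for $O_i$, from its law given $\pi$ and the messages of the shield of $u_i$ in $\Pi$. This law does not depend on $H$.
\item Player $i$ finds the first candidate on which $u_i$, with its neighbors in $H$, sends the message recorded for it in $\Pi$. The player adopts it as $O_i$, and broadcasts its index together with the second-round message of $u_i$. If there is no such candidate, the simulation fails.
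\item Now $O_1,\dots,O_h$ are public. Publicly sample all remaining wirings and link bits, conditioned on $\pi$, on $O_1,\dots,O_h$ and on the messages of the non-terminals in $\Pi$.
\item The neighborhoods of all non-terminals are now public, so everyone can compute their messages in every round. The players broadcast the messages of the terminals in rounds $3,\dots,r$, and the output is that of $\mathcal P$.
\end{enumerate}
Only Steps 3 and 5 involve communication, so the number of rounds and the message lengths are as claimed.

In a real execution on $G_H$, the first-round messages of the terminals are determined by $\pi$, $O_1,\dots,O_h$ and $H$. Hence Step 4 uses exactly the law of the remaining random edges given $(\Pi^H,O_1,\dots,O_h)$. It remains to show that the tuple $(\Pi,O_1,\dots,O_h)$ of the simulation is within $2\eps$ of the real tuple $(\Pi^H,O_1,\dots,O_h)$. We pass from the real tuple to the simulated one by three changes.

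First, for $i=1,\dots,h$ in turn, replace $O_i$ by a fresh sample from its law given $\pi$ and the report of its slot in the true mode. All other slot reports and slot wirings, including those already replaced, can be generated from $\pi$ and the real wirings of the other slots. So by Lemma~\ref{lem:resample} each replacement costs at most $\gamma$, and together they cost at most $h\gamma$.

Second, generate these fresh samples as in Steps 2 and 3. With infinitely many candidates, the first accepted one would have exactly the right law. Condition on $\pi$ and the shield messages, and let $P(m)$ be the probability that $u_i$ sends $m$. The expected index of the first accepted candidate is
\[
\sum_{m:\,P(m)>0}P(m)\cdot\frac1{P(m)}\le2^b .
\]
By Markov's inequality, stopping after $R$ candidates costs at most $2^b/R\le\eps/h$ per player, and $\eps$ in total.

Third, replace $\Pi^H$ by $\Pi^\emptyset$. By Lemma~\ref{lem:hide} this costs at most $3h^2L\gamma$. We have now reached the simulation, and the total cost is $h\gamma+\eps+3h^2L\gamma\le2\eps$.
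\end{proof}

\subsection{Proofs of Theorem~\ref{thm:lower} and Corollary~\ref{cor:red}}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $M=\max\{b,t,\lceil\log n\rceil\}$ and $\eps=1/(20r)$, and note that $r\le M$. Define $n_0=2$ and $n_j=n_{j-1}^{20}M^{26}$. By induction, $\log_Mn_j\le2.5\cdot20^j-1.5$. Suppose for a contradiction that $n\ge M^{3\cdot20^r}$, so that $n\ge n_r$.

We apply Lemma~\ref{lem:elim} $r$ times, with $h=n_{r-1},\dots,n_0$. Each application adds at most $b+\log(20rn)+1\le4M$ bits to the first round, so the first round never has more than $4M^2$ bits. The size condition of the lemma holds every time, because for large $M$,
\[
c_0\,n_{j-1}^{20}\,t^9\,(4M^2)^4\,(20M)^8\le n_{j-1}^{20}M^{26}=n_j .
\]
We obtain a protocol for $\Gap(2,1,t)$ with no communication and error at most $\frac13+2r\eps<\frac12$. This is impossible, since its output cannot depend on whether the two vertices are adjacent.

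For $r=1$, a single application with $h=2$ and $\eps=1/20$ shows that $n=O(t^9b^4)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:red}]
In a cluster of conductance $\phi$, the volume of a ball grows by a factor $1+\phi$ per step until it exceeds half the volume of the cluster. So the cluster has diameter at most $\alpha=O(\log n/\phi)$. Given a complete sequence, join two vertices whenever they share a cluster at some level, and let $d'$ be the distance in the resulting graph. Every edge of $G$ lies inside a cluster, so $d'\le d_G\le\alpha d'$. Thus $\alpha d'$ is an $\alpha$-approximation, and an $r$-round protocol for the sequence solves $\Gap(n,4r+1,\lceil\alpha(4r+1)\rceil)$. If $r\le\log n$, then Theorem~\ref{thm:lower} gives $n^{1/(3\cdot20^r)}\le\polylog(n)$, that is, $r=\Omega(\log\log n)$.
\end{proof}

\section{A Spanner in $O(\log\log n)$ Rounds}\label{sec:upper}

Let $\ell=2\lceil\log n\rceil$. A \emph{$p$-sample} of a multigraph keeps each edge independently with probability $p$. An order of the nodes has \emph{width} $D$ if every node has at most $D$ edges to later nodes. A multigraph that has such an order is \emph{$D$-degenerate}. A vertex \emph{announces} an incident edge by broadcasting the name of the other endpoint.

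\subsection{Sampling and ordering}

\begin{lemma}\label{lem:sample}
Let $\Gamma$ be a multigraph on $N\le n$ nodes. In expectation, at most $3N/p$ of its edges have their endpoints at distance more than $\ell$ in a $p$-sample of $\Gamma$.
\end{lemma}
\begin{proof}
Scan the edges in a fixed order while growing a subgraph $A$. Call an edge \emph{new} if its endpoints are at distance more than $\ell$ in the current $A$. Add a new edge to $A$ if it is in the sample. Then $A$ has no cycle of length at most $\ell$, so by the Moore bound (see~\cite{ADDJS93}) it has at most $N^{1+2/\ell}+N\le3N$ edges. Whether an edge is new is decided before we look at its coin, so the expected number of new edges is $\E|A|/p$. Every edge counted in the lemma is new.
\end{proof}

\begin{lemma}\label{lem:repeat}
Let $X$ be a random subset of the edges of a multigraph on $[n]$. Suppose that for every fixed $W\subseteq[n]$, the expected number of edges of $X$ inside $W$ is at most $D|W|$. Then w.h.p.\ the intersection of $O(\log n)$ independent copies of $X$ is $4D$-degenerate.
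\end{lemma}
\begin{proof}
Let $W_0=[n]$, and let $W_i$ be the set of nodes of $W_{i-1}$ that have more than $4D$ edges of the $i$th copy inside $W_{i-1}$. The $i$th copy is independent of $W_{i-1}$, so $\E|W_i|\le\frac12\E|W_{i-1}|$. W.h.p.\ the set $W_i$ is empty for some $i=O(\log n)$. Order the nodes by the step at which they leave.
\end{proof}

\begin{lemma}\label{lem:order}
Let $X$ be a $D$-degenerate multigraph on $[n]$, and let $p=\min\{1,c_1\log n/D\}$ for a large constant $c_1$. From $O(\log n)$ independent $p$-samples of $X$, one can compute w.h.p.\ an order of width $16D$ for $X$.
\end{lemma}
\begin{proof}
Start with $W=[n]$. In each step take a fresh sample, and remove from $W$ all nodes with at most $8Dp$ sampled edges inside $W$. By Chernoff bounds, w.h.p.\ this removes every node of degree at most $4D$ in $X[W]$, and no node of degree above $16D$. As $X[W]$ has at most $D|W|$ edges, at least half of $W$ is removed. Order the nodes by the step at which they leave.
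\end{proof}

\begin{lemma}[Ranking]\label{lem:rank}
Suppose that every vertex $u$ holds a list $\Lambda_u$ of at most $d$ of its neighbors. In one round of $O(\log^3n)$-bit messages, the vertices can announce a graph $K_0\subseteq G$ and agree on an order $\prec$ such that w.h.p.\ the following holds. For every vertex $w$ there are at most $200d^2$ pairs $(u,w')$ with
\[
w,w'\in\Lambda_u,\qquad w\prec w',\qquad d_{K_0}(w,w')>2\ell .
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be the multigraph on $[n]$ with an edge $ww'$, owned by $u$, for every $u$ and every pair $\{w,w'\}\subseteq\Lambda_u$. To report this edge of $\Gamma$, the vertex $u$ announces $uw$ and $uw'$ together. Each vertex owns at most $d^2$ edges.

The vertices report $O(\log n)$ independent $d^{-2}$-samples of $\Gamma$. Let $X$ be the set of edges of $\Gamma$ whose endpoints are at distance more than $\ell$ in every one of them. By Lemma~\ref{lem:sample}, applied to each $\Gamma[W]$, and Lemma~\ref{lem:repeat}, $X$ is $12d^2$-degenerate w.h.p. It contains every edge $ww'$ of $\Gamma$ with $d_{K_0}(w,w')>2\ell$.

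In the same round, the vertices report $O(\log n)$ further independent samples of $\Gamma$, at the rate that Lemma~\ref{lem:order} requires for $D=12d^2$. Everyone can tell which of these edges lie in $X$, and so can compute an order of width $192d^2$ for $X$. W.h.p.\ each vertex reports $O(\log n)$ edges per sample.
\end{proof}

\subsection{Reducing the out-degree}

Let $K$ be the graph of all edges announced so far, and let $\tau=\ell+(\ell+1)(4\ell+2)=O(\log^2n)$. An edge of $G$ is \emph{settled} if its endpoints are within distance $\tau$ in $K$. When all edges are settled, $K$ is a $\tau$-spanner. We say that the protocol is in \emph{state $\Delta$} if some edge set $F$ contains all unsettled edges and is oriented with out-degree at most $\Delta$, and every vertex knows its edges in $F$ and their directions.

\begin{lemma}\label{lem:reduce}
Let $n$ be sufficiently large and $\Delta\ge\log^4n$. Five rounds of $O(\log^4n)$-bit messages take the protocol from state $\Delta$ to state $\Delta^{7/8}$ w.h.p.
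\end{lemma}
\begin{proof}
\emph{Step 1: bounding the maximum degree (two rounds).} Apply Lemma~\ref{lem:rank} with $\Lambda_u$ the set of out-neighbors of $u$ and $d=\Delta$. Let $m=\lceil\Delta^{6/7}\rceil$. Let $T_u$ be the last $m$ elements of $\Lambda_u$ in the order $\prec$, or all of $\Lambda_u$ if there are fewer. In the second round, $u$ broadcasts the first element of $T_u$, and announces its edges to $O(\log n)$ independent random elements of $T_u$. Let $F_1$ be the set of edges $u\to w$ with $w\in T_u$. Let $F_2$ be the set of edges of $F\setminus F_1$ that are still unsettled. Both endpoints of an edge know whether it is in $F_1$ or $F_2$.

Consider an edge $u\to w$ outside $F_1$. Then $|T_u|=m$, and $w$ precedes all of $T_u$. If at least half of $T_u$ is within distance $2\ell$ of $w$ in $K_0$, then w.h.p.\ $u$ announces an edge to one of these vertices, which settles $uw$. Otherwise $u$ contributes at least $m/2$ of the pairs counted for $w$ in Lemma~\ref{lem:rank}. So $w$ has at most $400\Delta^2/m$ incoming edges in $F_2$. The maximum degree of $F_2$ is therefore at most $\Delta_2=401\Delta^{8/7}$.

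\medskip
\emph{Step 2: making $F_2$ sparse (two rounds).} We perform $O(\log n)$ independent runs of the following procedure in parallel.
\begin{enumerate}
\item Publicly choose a set $C$ that contains each vertex independently with probability $q=\Delta_2^{-3/4}$. Let $\Lambda_u$ be the set of $F_2$-neighbors of $u$ in $C$. Since $\Delta_2^{1/4}\ge\log^{8/7}n$, w.h.p.\ all these lists have size at most $d=2\Delta_2^{1/4}$. Apply Lemma~\ref{lem:rank}.
\item Every $u$ with a nonempty list announces its edge to the last element $f(u)$ of $\Lambda_u$. The vertices also announce an independent $(1/\Delta_2)$-sample of $F_2$, with each edge sampled by its endpoint of smaller name. This is $O(\log n)$ edges per vertex w.h.p.
\end{enumerate}
Let $X$ be the set of edges of $F_2$ that have no path of length at most $\tau$ among the edges announced in one run. We claim that for every fixed $W$, the expected number of edges of $X$ inside $W$ is $O(\Delta_2^{3/4})|W|$. The failure events of the run have probability at most $n^{-2}$, and so contribute at most $|W|$.

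Let $W'$ be the set of vertices of $W$ that have an $F_2$-neighbor in $C\cap W$. A vertex of degree $x$ in $F_2[W]$ lies outside $W'$ with probability $(1-q)^x$, and $x(1-q)^x\le1/q$. So in expectation at most $|W|/q=\Delta_2^{3/4}|W|$ edges of $F_2[W]$ have an endpoint outside $W'$.

We partition $W'$ into groups. For each $u\in W'$, fix an $F_2$-neighbor $c(u)\in C\cap W$. If $d_{K_0}(c(u),f(u))\le2\ell$, put $u$ into a group indexed by $c(u)$. Otherwise let $u$ form a group by itself. In the second case $c(u)\prec f(u)$, so by Lemma~\ref{lem:rank} this happens for at most $200d^2$ vertices $u$ with the same $c(u)$. The number of groups is thus at most $(1+200d^2)|C\cap W|$. Any two vertices of a group are joined by an announced path of length at most $4\ell+2$.

Contract the groups in $F_2[W']$. The groups do not depend on the $(1/\Delta_2)$-sample, so Lemma~\ref{lem:sample} applies. In expectation, all but
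\[
3\Delta_2\cdot(1+200d^2)\cdot q|W|=O(\Delta_2^{3/4})|W|
\]
edges have a path of at most $\ell$ sampled edges in the contracted graph. Such a path expands to an announced path of length at most $\tau$. This proves the claim.

Let $F_3$ be the set of edges of $F_2$ that are still unsettled after all runs. By Lemma~\ref{lem:repeat}, w.h.p.\ $F_3$ is $D$-degenerate for a fixed $D=\Theta(\Delta_2^{3/4})=\Theta(\Delta^{6/7})$.

\medskip
\emph{Step 3: orienting $F_3$ (one round).} Use public coins to define the $O(\log n)$ samples of $F_3$ required by Lemma~\ref{lem:order}. By a Chernoff bound applied to a fixed order of width $D$, each sample is $k$-degenerate w.h.p., for some $k=O(\log n)$. Such a graph can be reconstructed in one round, as in~\cite{BMN11}. Every vertex sends its degree in the sample and the first $k$ power sums of the names of its neighbors, modulo a prime in $(n,2n]$. By Newton's identities these determine the neighbors of any vertex of degree at most $k$. Decode such a vertex, subtract its edges from the other messages, and repeat.

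Everyone now computes an order of width $16D$, and $F_3$ is oriented towards later vertices. The set $F_1\cup F_3$ contains all unsettled edges and has out-degree at most $m+16D\le\Delta^{7/8}$. The longest messages are those of Step 2, which makes $O(\log n)$ calls to Lemma~\ref{lem:rank}.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:upper} and Corollary~\ref{cor:tight}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Orienting each edge towards its endpoint of larger name gives state $n$. Apply Lemma~\ref{lem:reduce} as long as $\Delta>b/\lceil\log n\rceil$. For a suitable $c$, this threshold is at least $\log^4n$, and the messages fit in $b$ bits. The threshold is also at least $\sqrt b$, and after $i$ applications $\Delta=n^{(7/8)^i}$. So we stop after $O\big(1+\log\frac{\log n}{\log b}\big)$ applications. In one last round, every vertex announces all its outgoing edges in $F$. Now every edge is settled, and we output $K$.
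\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The spanner of Theorem~\ref{thm:upper} gives an $\alpha$-approximation for all pairs. Conversely, an $r$-round protocol that $\alpha$-approximates the distance between vertices $1$ and $2$ solves $\Gap(n,4r+1,t)$ for $t=\lceil\alpha(4r+1)\rceil$. We may assume that $r\le\log n$. Then $\max\{b,t,\lceil\log n\rceil\}\le b^{O(1)}$, and Theorem~\ref{thm:lower} gives $20^r=\Omega(\log n/\log b)$. Together with $r\ge1$, this is the claimed bound.
\end{proof}

\end{document}
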